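\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amsthm}

\newcommand{\Imag}{\mathop{\rm Im}\nolimits}
\newcommand{\Det}{\mathop{\rm Det}\nolimits}
\newcommand{\diag}{\mathop{\rm diag}\nolimits}
\newcommand{\cof}{\mathop{\rm cof}\nolimits}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}
\title{On the relation between quaternionic determinants and Hilbert's 17th problem for quaternary quartics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every nonnegative quartic form $f$ in four variables is the determinant of a $2\times2$ skew-Hermitian quaternionic matrix of linear forms plus one square. We deduce that $(l_1^2+l_2^2)f$ is a sum of five squares for some linear forms $l_1,l_2$, not both zero. This answers a question of Blekherman, and neither the degree of the multiplier nor the number of squares can be lowered.
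\end{abstract}

\section{Introduction}
\label{sec:intro}

A real form $f$ is certainly nonnegative if there is a nonzero nonnegative form $q$, called a multiplier, such that
$$qf=g_1^2+\dots+g_r^2$$
with real forms $g_i$. By Artin's solution of Hilbert's 17th problem \cite{Artin} every nonnegative form has a multiplier, and it remains to determine how small $\deg q$ and $r$ can be. Hilbert \cite{Hil1} showed that the two smallest cases in which a constant multiplier does not always exist are ternary sextics and quaternary quartics. In 1893 he proved that for ternary sextics a quadratic multiplier suffices \cite{Hil2}.

Here we settle the other case, through a link between nonnegative quartics and determinants of quaternionic matrices. Unless otherwise stated, a quartic is a real form of degree four in $x=(x_1,x_2,x_3,x_4)$.

Blekherman [\citen{Ble}, Question after Corollary 2.8] asked whether every nonnegative quartic has a quadratic multiplier, and showed that this fails for quaternary sextics and for quartics in seven variables. The best result so far is due to Pasechnik \cite{Pas}, who proved that a product of two quadratic forms suffices. He also conjectured that for a nonnegative quartic $au^2+2bu+c$, where $u$ is one of the variables and $a,b,c$ are forms in the other three, the coefficient $a$ is a multiplier. With no control on the degree of the denominators, Pfister's theorem \cite{Pfi} writes a nonnegative quartic as a sum of eight squares of rational functions, and Benoist \cite{Ben} lowered eight to seven. Scheiderer \cite{Sch} proved that five squares suffice for those quartics that are already sums of squares of forms.

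The extreme rays of the cone of nonnegative quartics were first studied by Choi and Lam \cite{CL}. Blekherman, Hauenstein, Ottem, Ranestad and Sturmfels \cite{BHORS} proved that the Zariski closure of those that are not sums of squares is the variety of symmetroids, i.e., of determinants of complex symmetric $4\times4$ matrices of linear forms. We will work with the analogue of a notion that Milton \cite{Mil} introduced for quasiconvex quadratic forms:

\begin{Definition}
\label{def:extremal}
A nonzero nonnegative quartic $f$ is called extremal if $f-h^2$ takes a negative value for every nonzero real quadratic form $h$.
\end{Definition}

Harutyunyan and Milton \cite{HM} detect extremal elasticity tensors by means of a determinant and its cofactors, and this idea is our starting point. We prove that every nonnegative quartic $f$ is a quaternionic determinant plus a single square. It follows that $f$ has a quadratic multiplier of rank at most two with $r=5$, and that $f$ is a sum of five squares of rational functions with a common quadratic denominator. All these bounds are sharp (Theorem~\ref{th:main}). We also show that Pasechnik's conjecture is false (Example 3), and we characterize the extremal quartics through the cofactors of the determinant (Theorem~\ref{th:extremal}). The proof of the representation is not constructive, and we do not count the representations of a given quartic.

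\section{Motivations for studying determinants}
\label{sec:motivation}

One motivation for the question comes from optimization. For a given $f$ the condition that $qf$ be a sum of squares is a semidefinite constraint on $q$. If a quadratic $q$ always exists, then the nonnegativity of any polynomial of degree four in three variables is decided by one semidefinite program, with blocks of sizes $4$ and $20$.

Determinants enter as follows. A quasiconvex quadratic form on $3\times3$ matrices corresponds to a nonnegative biquadratic form $x^TT(y)x$. Subtracting a square replaces $T$ by $T-ll^T$, with $l$ linear in $y$, and
$$\det(T-ll^T)=\det T-\sum_{i,j}l_il_j\cof_{ij}(T).$$
In \cite{HM} this identity is used to decide whether any square can be subtracted; see also \cite{HH}. A nonnegative quartic with a real zero has a similar matrix, since in suitable coordinates
\begin{equation}
\label{eq:y.matrix}
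f=au^2+2bu+c,\qquad af=(au+b)^2+\det\begin{bmatrix}a&b\\ b&c\end{bmatrix}.
\end{equation}
The determinant in (\ref{eq:y.matrix}) is a nonnegative ternary sextic. It need not be a sum of squares \cite{Pas}, and this is the source of the second quadratic factor in Pasechnik's multiplier.

The point of view of \cite{HM} suggests subtracting squares first. A quadratic multiplier of $f-h^2$ is also a multiplier of $f$, so the difficulty lies with the extremals, and by \cite{BHORS} one expects these to be determinants themselves. Symmetroids depend on $25$ parameters, squares on $10$, and quartics on $35$. Thus there is just enough room for every nonnegative quartic to be a determinant plus one square. To prove this we need a real form of the space of symmetric matrices on which the determinant is nonnegative, and the quaternions provide one. The cofactors then describe the first variation of the determinant, and they also decide which squares can be subtracted from it.

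\section{Skew-Hermitian quaternionic matrices}
\label{sec:quaternions}

Let $\mathbb H=\mathbb C\oplus\mathbb C\qj$ be the quaternions, with the Euclidean inner product $\langle\cdot,\cdot\rangle$, and let $\Imag\mathbb H$ be the span of $\qi,\qj,\qk$. Set
$$\chi(\alpha+\beta\qj)=\begin{bmatrix}\alpha&\beta\\-\bar\beta&\bar\alpha\end{bmatrix},\qquad \alpha,\beta\in\mathbb C,$$
so that $\det\chi(\lambda)=|\lambda|^2$. Applying $\chi$ to the entries of a $2\times2$ quaternionic matrix $G$ gives a complex $4\times4$ matrix $\chi(G)$, and $\chi$ respects products and conjugate transposes. The number $\Det G=\det\chi(G)$ is the Study determinant \cite{Asl}. It was used in \cite{NS} as an example of a nonnegative quartic in $16$ variables that is not a sum of squares.

Let $V$ be the ten-dimensional real space of skew-Hermitian matrices
$$A=\begin{bmatrix}X&B\\-\bar B&Y\end{bmatrix},\qquad X,Y\in\Imag\mathbb H,\quad B\in\mathbb H.$$
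The group $\mathcal G=\{G:|\Det G|=1\}$ acts on $V$ by $A\mapsto G^*AG$ and preserves $\Det A$. It contains the unitary matrices and the matrices $\diag(s,1/s)$ with $s>0$. If $X\neq0$, then $X^{-1}=-X/|X|^2$, and
\begin{equation}
\label{eq:schur}
G=\begin{bmatrix}1&-X^{-1}B\\0&1\end{bmatrix}\quad\text{gives}\quad
G^*AG=\begin{bmatrix}X&0\\0&W/|X|^2\end{bmatrix},
\end{equation}
where $W=|X|^2Y-\bar BXB\in\Imag\mathbb H$. Therefore
\begin{equation}
\label{eq:three.squares}
|X|^2\Det A=|W|^2
\end{equation}
and
\begin{equation}
\label{eq:Det}
\Det A=|X|^2|Y|^2-2\langle Y,\bar BXB\rangle+|B|^4.
\end{equation}
By continuity both identities hold on all of $V$, and $\Det A\geq0$.

Every nonzero $A\in V$ can be brought by $\mathcal G$ to the form $\diag(X,Y)$ with $X\neq0$. Indeed, there is a vector $v\in\mathbb H^2$ with $v^*Av\neq0$: if both diagonal entries vanish take $v=(1,\bar B\qi)^T$. We normalize $v$, complete it to a unitary matrix, and then use (\ref{eq:schur}).

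Associated with $A$ is the complex matrix
$$S(A)=\diag(\chi(\qj),\chi(\qj))\,\chi(A),\qquad \det S(A)=\Det A.$$
It is symmetric, because $(\chi(\qj)\chi(\lambda))^T=-\chi(\qj)\chi(\bar\lambda)$ for all $\lambda\in\mathbb H$. The matrices $\chi(\qj)\chi(\lambda)$ with $\lambda=1,\qi,\qj,\qk$ form a basis of the complex $2\times2$ matrices, and the last three form a basis of the symmetric ones. Hence $S$ identifies $V\otimes\mathbb C$ with the space of all complex symmetric $4\times4$ matrices.

By a \textit{linear matrix} we mean a real linear map $A:\mathbb R^4\to V$. Its entries $X,Y,B$ are then quaternion-valued linear forms in $x$. We need two facts about linear matrices.

\begin{Lemma}
\label{lem:singular}
Assume $A$ is a linear matrix with $\Det A(x)\equiv0$. Then there are $G_n\in\mathcal G$ such that $G_n^*AG_n\to0$.
\end{Lemma}

\begin{proof}
We may assume $A(x_0)\neq0$ for some $x_0$. After acting by $\mathcal G$ we have $A(x_0)=\diag(X_0,Y_0)$ with $X_0\neq0$, and $Y_0=0$ since the determinant vanishes. By (\ref{eq:Det}) the coefficient of $t^2$ in $\Det A(x+tx_0)$ is $|X_0|^2|Y(x)|^2$, thus $Y\equiv0$. Now (\ref{eq:Det}) gives $B\equiv0$, and we take $G_n=\diag(1/n,n)$.
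\end{proof}

\begin{Lemma}
\label{lem:rank.two}
For every linear matrix $A$ there is a unit vector $v\in\mathbb H^2$ such that the linear map $x\mapsto v^*A(x)v$ from $\mathbb R^4$ to $\Imag\mathbb H$ has rank at most two.
\end{Lemma}

\begin{proof}
Let $M_v$ be the real $3\times4$ matrix of this map, and suppose that $M_v$ has rank three for all $v$ in the unit sphere $\mathbb S^7$. For a unit quaternion $\lambda\in\mathbb S^3$ we have $M_{v\lambda}=\rho_\lambda M_v$, where $\rho_\lambda\in SO(3)$ is the rotation $p\mapsto\bar\lambda p\lambda$ of $\Imag\mathbb H$. The matrix $(M_vM_v^T)^{-1/2}M_v$ has orthonormal rows, and there is exactly one way to complete it by a top row to a matrix $O_v\in SO(4)$. The map $v\mapsto O_v$ is continuous, and
$$O_{v\lambda}=\diag(1,\rho_\lambda)\,O_v.$$
Fix $v$. The map $\lambda\mapsto v\lambda$ from $\mathbb S^3$ to $\mathbb S^7$ is null-homotopic, hence so is the map $\lambda\mapsto\diag(1,\rho_\lambda)$ from $\mathbb S^3$ to $SO(4)$. Consider the double covering $\mathbb S^3\times\mathbb S^3\to SO(4)$ that sends $(\mu,\nu)$ to $p\mapsto\bar\mu p\nu$. Our map lifts to $\lambda\mapsto(\lambda,\lambda)$, and the homotopy lifts as well. Thus the identity map of $\mathbb S^3$ is null-homotopic, which is a contradiction.
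\end{proof}

\section{Determinantal quartics and their cofactors}
\label{sec:determinantal}

Let $R=\mathbb C[x_1,x_2,x_3,x_4]$, and let $\mathbb P^3$ denote complex projective space.

\begin{Definition}
\label{def:cofactor}
Assume $S$ is a symmetric $4\times4$ matrix of linear forms in $R$. We denote by $I(S)\subset R$ the ideal generated by the cofactors of $S$, and by $Z(S)\subset\mathbb P^3$ the scheme that it defines. For a linear matrix $A$ we write $I(A)$ and $Z(A)$ when $S=S(A(x))$.
\end{Definition}

The ideal does not change when $S$ is multiplied on either side by a constant invertible matrix, so $I(G^*AG)=I(A)$ for $G\in\mathcal G$. The next theorem is a special case of results of Kutz \cite{Kutz}, Goto and Tachibana \cite{GT}, and J\'ozefiak \cite{Joz}.

\begin{Theorem}
\label{th:resolution}
The ideal $I(S)$ has height at most three. If $Z(S)$ is finite, then the height is three and there is an exact sequence of graded modules
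$$0\to R(-5)^6\to R(-4)^{15}\to R(-3)^{10}\to R\to R/I(S)\to0.$$
\end{Theorem}

Consequently, if $Z(S)$ is finite, then $R/I(S)$ is Cohen--Macaulay of dimension one, with Hilbert series
\begin{equation}
\label{eq:hilbert}
\frac{1-10t^3+15t^4-6t^5}{(1-t)^4}=1+4t+10t^2+10t^3+10t^4+\cdots.
\end{equation}
In particular $Z(S)$ has length ten, $I(S)$ is saturated, and a form that vanishes at no point of $Z(S)$ is not a zero divisor in $R/I(S)$.

We now give three examples.\\

\textbf{Example 1.} Take $X=x_1\qi+x_2\qj$, $Y=x_2\qi-x_1\qj+x_1\qk$ and $B=x_3$. Then $\langle Y,\bar BXB\rangle=0$, and by (\ref{eq:Det})
$$\Det A+x_4^4=(x_1^2+x_2^2)(2x_1^2+x_2^2)+x_3^4+x_4^4.$$
This quartic is positive definite. It defines a nonsingular surface in $\mathbb P^3$, since the binary quartic in it has four distinct roots.\\

\textbf{Example 2.} The form of Choi and Lam \cite{CL},
$$Q=x_4^4+x_1^2x_2^2+x_2^2x_3^2+x_3^2x_1^2-4x_1x_2x_3x_4,$$
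is nonnegative and is not a sum of squares. Substituting
$$X=x_1\qj+x_2\qk,\qquad Y=-x_3\qi+\tfrac14X,\qquad B=x_4+\tfrac12(x_1\qj-x_2\qk)$$
in (\ref{eq:Det}) gives $\Det A=Q$. By (\ref{eq:three.squares}), $(x_1^2+x_2^2)Q$ is a sum of three squares.\\

\textbf{Example 3.} For $t>0$ consider the nonnegative quartic
$$f_t=Q+t(x_1x_2-x_3x_4)^2.$$
By Example 2, $(x_1^2+x_2^2)f_t$ is a sum of five squares. On the other hand $f_t$ has the form (\ref{eq:y.matrix}) with $u=x_3$ and $a=x_1^2+x_2^2+tx_4^2$. We claim that for $t>4$ the form $af_t$ is not a sum of squares, contrary to the conjecture in \cite{Pas}.

\begin{proof}
The substitution $x=(y,z,yz,1)$ turns $af_t$ into a multiple of Motzkin's polynomial,
$$F=(y^2+z^2+t)(y^4z^2+y^2z^4-3y^2z^2+1).$$
Such multiples were considered by Reznick \cite{Rez}, and we use the usual Newton polygon argument. Suppose $F=\sum_kg_k^2$. The exponents in $g_k$ lie in half the Newton polygon of $F$, which has the vertices $(0,0)$, $(1,0)$, $(3,1)$, $(1,3)$, $(0,1)$. Moreover $g_k$ vanishes at the four points $(\pm1,\pm1)$. Hence
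\begin{align*}
g_k={}&\alpha_k(1-y^2z^2)+\beta_ky(1-z^2)+\gamma_kz(1-y^2)\\
&+\delta_kyz(y^2-1)+\epsilon_kyz(z^2-1).
\end{align*}
Comparing the coefficients of $1$, $y^6z^2$, $y^2z^6$ and $y^4z^4$ we get
$$\sum\alpha_k^2=t,\qquad\sum\delta_k^2=\sum\epsilon_k^2=1,\qquad\sum\alpha_k^2+2\sum\delta_k\epsilon_k=2.$$
By the Cauchy--Schwarz inequality, $t\leq4$.
\end{proof}

\section{Nonnegative quartics as a determinant plus a square}
\label{sec:main}

We can now state and prove the main result.

\begin{Theorem}
\label{th:main}
Assume $f$ is a nonnegative quartic form in four variables.
\begin{itemize}
\item[(i)] There are a linear matrix $A$ and a real quadratic form $h$ such that
$$f=\Det A+h^2.$$
\item[(ii)] There is a nonzero form $q=l_1^2+l_2^2$, with $l_1,l_2$ real linear forms, such that $qf$ is a sum of five squares of real cubic forms and $q^2f$ is a sum of five squares of real quartic forms.
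\item[(iii)] These bounds are sharp. If $f$ is not a sum of squares, then it has no multiplier of degree less than two and no quadratic multiplier of rank one. Almost every positive definite $f$ is not a sum of four squares of real rational functions, and has no quadratic multiplier with $r\leq4$.
\end{itemize}
\end{Theorem}

\begin{proof}
Part (i) is proved in Steps 1--3 by the continuity method that Hilbert devised for ternary quartics \cite{Hil1}; see also \cite{Sch}. Let $L$ be the real vector space of linear matrices, with any norm, and let
$$\Psi:L\times\mathbb R[x]_2\to\mathbb R[x]_4,\qquad\Psi(A,h)=\Det A+h^2.$$
Denote by $U$ the set of positive definite quartics that define a nonsingular surface in $\mathbb P^3$.\\

\textbf{Step 1: The image of $\Psi$ is closed.} Suppose $f_n=\Det A_n+h_n^2$ converges to $f$. Both summands lie between $0$ and $f_n$, so the sequences $\Det A_n$ and $h_n$ are bounded. As in \cite{KN}, we choose representatives of small norm: replacing $A_n$ by another element of its orbit we may assume
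\begin{equation}
\label{eq:minimal}
\|G^*A_nG\|\geq\|A_n\|-1\qquad\text{for all}\qquad G\in\mathcal G.
\end{equation}
If the sequence $A_n$ is unbounded, then along a subsequence $\|A_n\|\to\infty$ and $A_n/\|A_n\|$ converges to some $A_\infty$. We have $\Det A_\infty\equiv0$, while (\ref{eq:minimal}) gives $\|G^*A_\infty G\|\geq1$ for all $G\in\mathcal G$. This contradicts Lemma~\ref{lem:singular}. Thus a subsequence of $(A_n,h_n)$ converges, and $\Psi$ maps its limit to $f$.\\

\textbf{Step 2: If $f=\Psi(A,h)\in U$, then the differential of $\Psi$ at $(A,h)$ is surjective.} Let $S=S(A(x))$. The differential is
\begin{equation}
\label{eq:differential}
(A',h')\mapsto\sum_{i,j=1}^4S(A')_{ij}\cof_{ij}(S)+2hh'.
\end{equation}
It is enough to show that its complexification is surjective. After complexification $S(A')$ runs through all symmetric matrices of linear forms in $R$. Hence the complexified image is $I(A)_4+hR_2$.

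The partial derivatives of $f=\det S+h^2$ are
$$\partial_kf=\sum_{i,j=1}^4\partial_kS_{ij}\cof_{ij}(S)+2h\,\partial_kh.$$
A common zero of $h$ and of the cofactors would therefore be a singular point of the surface $f=0$. So $h$ vanishes at no point of $Z(A)$. Since every curve in $\mathbb P^3$ meets the zero set of $h$, the scheme $Z(A)$ is finite. By the consequences of Theorem~\ref{th:resolution}, multiplication by $h$ is an injective map
$$(R/I(A))_2\to(R/I(A))_4.$$
Both spaces have dimension ten by (\ref{eq:hilbert}). The map is thus surjective, which means $I(A)_4+hR_2=R_4$.\\

\textbf{Step 3: Proof of (i).} The positive definite quartics form an open convex cone in the $35$-dimensional space $\mathbb R[x]_4$. If one of them is singular at $p\in\mathbb P^3$, then $p\neq\bar p$ and it is singular at $\bar p$ too. Being singular at two distinct points imposes eight independent linear conditions on a complex quartic: for the first two coordinate points, the coefficients of $x_1^3x_k$ and $x_2^3x_k$, $k=1,\dots,4$, must vanish. So the real quartics that are singular at a given non-real point $p$ form a space of dimension $27$. As $p$ depends on six real parameters, the singular positive definite quartics form a relatively closed semialgebraic set of dimension at most $33$. Removing such a set does not disconnect the cone. Hence $U$ is open, connected, and dense in the cone of nonnegative quartics.

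The intersection of $U$ with the image of $\Psi$ is closed in $U$ by Step 1, open by Step 2, and nonempty by Example 1. Therefore it is all of $U$. By Step 1 again, the image contains every nonnegative quartic.\\

\textbf{Step 4: Proof of (ii).} Write $f=\Det A+h^2$. Take $v$ from Lemma~\ref{lem:rank.two}, complete it to a unitary matrix $G$ with first column $v$, and replace $A$ by $G^*AG$. Now the entry $X:\mathbb R^4\to\Imag\mathbb H$ has rank at most two, so $|X|^2=l_1^2+l_2^2$ with real linear forms $l_1,l_2$.

If $X\equiv0$, then $f=(|B|^2)^2+h^2$ by (\ref{eq:Det}), and $q=x_1^2$ works. Otherwise set $q=|X|^2$. The cubic $W=|X|^2Y-\bar BXB$ takes values in $\Imag\mathbb H$, so it has three real components, and the quartic $XW$ has four. By (\ref{eq:three.squares}),
$$qf=|W|^2+(l_1h)^2+(l_2h)^2,\qquad q^2f=|XW|^2+(qh)^2.$$
Each right-hand side is a sum of five squares.\\

\textbf{Step 5: Proof of (iii).} A multiplier has even degree, so one of degree less than two is constant. If $l^2f=\sum g_i^2$ with $l\neq0$ linear, then every $g_i$ vanishes on the real plane $l=0$ and is divisible by $l$. In both cases $f$ is a sum of squares. Example 2 shows that not every nonnegative quartic is one.

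For the number of squares we use the Noether--Lefschetz theorem, an idea of Colliot-Th\'el\`ene \cite{CT}. The theorem states that outside a countable union of proper algebraic subsets of $R_4$, the surface $f=0$ is nonsingular and its Picard group is generated by the class of a plane section \cite{GH}. The real points of this union have measure zero. For $f$ outside it, $\mathcal O=R/(f)$ is a unique factorization domain [\citen{Har}, Exercise II.6.3], and its units are the nonzero constants. Fix such a positive definite $f$. Complex conjugation acts on $\mathcal O$.

We claim that if $f$ divides $g_1^2+\dots+g_4^2$, with $g_i$ real polynomials, then $f$ divides each $g_i$. Let $\alpha$ and $\beta$ be the classes of $g_1+ig_2$ and $g_3+ig_4$ in $\mathcal O$. Then
$$\alpha\bar\alpha=-\beta\bar\beta.$$
If one of $\alpha,\beta$ is zero, then so is the other, and the claim follows. Otherwise we divide by their greatest common divisor, which preserves the equation, and assume that they are coprime. Then $\beta$ divides $\bar\alpha$. Also $\alpha$ divides $\bar\beta$, so $\bar\alpha$ divides $\beta$. Hence $\beta=c\bar\alpha$ with $c\in\mathbb C$, and the equation gives $|c|^2=-1$, a contradiction.

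By the claim, $qf$ is not a sum of four squares of cubics for any nonzero quadratic $q$. If $f$ were a sum of four squares of rational functions, take an identity $p^2f=g_1^2+\dots+g_4^2$ with $p\neq0$ of least degree. Then $f$ divides all $g_i$, hence it divides $p$, and division by $f^2$ lowers the degree of $p$. This contradiction completes the proof.
\end{proof}

\section{Extremal quartics}
\label{sec:extremal}

By Theorem~\ref{th:main} every extremal quartic is a determinant. The cofactors tell us exactly which determinants occur.

\begin{Theorem}
\label{th:extremal}
Assume $f$ is a nonnegative quartic that is not a sum of squares. Then the following conditions are equivalent:
\begin{itemize}
\item[(a)] $f$ is extremal in the sense of Definition~\ref{def:extremal};
\item[(b)] $f$ spans an extreme ray of the cone of nonnegative quartics;
\item[(c)] $f=\Det A$ for a linear matrix $A$ such that all points of $Z(A)$ are real.
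\end{itemize}
\end{Theorem}

\begin{proof}
We will use two known facts about a nonnegative quartic that is not a sum of squares. First, it has finitely many real projective zeros, by a theorem of Choi, Lam and Reznick \cite{CLR}. Second, its Hessian has rank at least two at each of them. Indeed, write the quartic as in (\ref{eq:y.matrix}) and suppose $a=l^2$. Then $b=lb_1$ for a quadratic form $b_1$, where we take $b_1=0$ if $l=0$, and the quartic equals $(lu+b_1)^2+(c-b_1^2)$. The last term is a nonnegative ternary quartic, which is a sum of squares by \cite{Hil1}.

In Steps 1 and 2 we assume that $f=\Det A$.\\

\textbf{Step 1: The form near a real zero.} Let $p$ be a real zero of $f$, and work in an affine chart around $p$. We have $A(p)\neq0$, since otherwise $f$ would vanish to order four at $p$. After acting by $\mathcal G$ we may assume $X(p)\neq0$, so that $f=|W|^2/|X|^2$ near $p$ and $W(p)=0$. By (\ref{eq:schur}) the cofactors generate, near $p$, the same ideal as the three components of $W$. In particular the real points of $Z(A)$ are exactly the real zeros of $f$.

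By the second fact two components of $W$ have independent differentials at $p$. Call them $\xi,\eta$ and complete them to real analytic coordinates $\xi,\eta,\zeta$ centered at $p$. As $p$ is an isolated real zero, the components of $W$ generate an ideal
$$J_p=(\xi,\eta,\zeta^{k(p)}),\qquad1\leq k(p)<\infty,$$
in the ring of real analytic germs at $p$. Thus $Z(A)$ has an isolated point of length $k(p)$ at $p$. Near $p$ the form $f$ lies between two positive multiples of $\xi^2+\eta^2+\zeta^{2k(p)}$. Restricting to the curve $\xi=\eta=0$ we see that
\begin{equation}
\label{eq:local.ideal}
J_p=\{\varphi:\ \varphi^2\leq Cf\text{ near }p\text{ for some }C>0\}.
\end{equation}
So $J_p$ depends only on $f$. Set $N(f)=\sum_pk(p)$, the sum being over all real zeros.\\

\textbf{Step 2: $N(f)=10$ if all points of $Z(A)$ are real, and $N(f)\leq9$ otherwise.} If all points are real, then $Z(A)$ is finite and has length ten.

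Suppose now that $Z(A)$, which may be infinite, has a non-real point $p_0$. Consider the variety $\Gamma$ of pairs $(S,p)$, where $S$ is a complex symmetric $4\times 4$ matrix of linear forms and $p\in Z(S)$. It is irreducible, since it is a fiber bundle over $\mathbb P^3$ and the symmetric matrices of rank at most two form an irreducible variety. The pairs with $Z(S)$ finite form a Zariski open subset of $\Gamma$. This subset is nonempty, by Example 1 and Step 2 of the previous proof, and so it is dense in the usual topology. Hence there are pairs $(S_n,p_n)\in\Gamma$ converging to $(S(A),p_0)$ with $Z(S_n)$ of length ten.

Choose small disjoint balls around the real zeros $p$ of $f$, whose closures avoid $p_0$. In the ball around $p$, after the constant change of basis used in Step 1, the upper left $2\times2$ block of $S_n$ is invertible for large $n$. There $Z(S_n)$ is defined by the three entries of the Schur complement of this block. These converge uniformly to three functions that define $Z(A)$ in the ball. By the conservation of the multiplicity of an isolated zero of a holomorphic map from $\mathbb C^3$ to $\mathbb C^3$, the part of $Z(S_n)$ in the ball has length $k(p)$ for large $n$. As $p_n$ lies outside all the balls, $N(f)+1\leq10$.\\

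\textbf{Step 3: (a) and (c) are equivalent.} Assume (a). By Theorem~\ref{th:main} we have $f=\Det A$. If $Z(A)$ has a non-real point, then $N(f)\leq9$. Since real quadratic forms make up a space of dimension ten, some quadratic form $h\neq0$ belongs to every $J_p$. By (\ref{eq:local.ideal}) and compactness $h^2\leq Cf$ everywhere, contrary to (a).

Conversely, assume (c) and let $h^2\leq f$. By (\ref{eq:local.ideal}) the form $h$ vanishes on the scheme $Z(A)$. The ideal $I(A)$ is saturated and is generated by cubics, so $h=0$.\\

\textbf{Step 4: (a) and (b) are equivalent.} If (b) holds and $0\neq h^2\leq f$, then $f$ is a positive multiple of $h^2$, which is excluded. Thus (b) implies (a).

Assume (a), and let $g\neq0$ be a quartic with $0\leq g\leq f$. Then $g$ is extremal, so it is not a sum of squares, and $N(g)=N(f)=10$ by Steps 2 and 3. Every real zero $p$ of $f$ is a zero of $g$, and by (\ref{eq:local.ideal}) the ideal $J_p$ of $g$ is contained in that of $f$. Since the total lengths agree, $f$ and $g$ have the same real zeros and the same ideals. By Step 1 and compactness,
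\begin{equation}
\label{eq:comparable}
f\leq Cg\qquad\text{for some}\qquad C>0.
\end{equation}
Now let $g_1\neq0$ be any quartic with $0\leq g_1\leq f$, and let $t\geq1$ be the largest number for which $g=f-tg_1$ is nonnegative. If $g\neq0$, then (\ref{eq:comparable}) gives $g_1\leq Cg$, so $t$ could be increased by $1/C$. Hence $f=tg_1$, which proves (b).
\end{proof}

\newcommand{\dummyend}{}

\end{document}
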